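# Interior hot spots in convex domains of dimension thirteen, and interior critical points in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the hot spots conjecture for convex domains is false in every dimension $n\ge13$. Counterexamples were previously known only in unspecified, sufficiently large dimensions. We also show that for every $n\ge3$ the first nonconstant Neumann eigenfunction of a convex domain can have an interior critical point. This range of dimensions is sharp. Both results hold in Euclidean, spherical and hyperbolic space.

## 1. Introduction

A *body* is a nonempty bounded open convex set. Let $\mu=\mu(\Omega)$ be the first positive Neumann eigenvalue of $\Omega$ and $u$ a corresponding eigenfunction. We call $\Omega$ *simple* if $\mu$ is simple. The convex form of Rauch's hot spots conjecture says that $u$ attains its extrema on $\partial\Omega$. See Kawohl [Ka], Bañuelos–Burdzy [BB] and, for centrally symmetric bodies, Jerison [Je].

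**Known results in dimension two.** The conjecture fails for domains with holes [BW] and holds for triangles [JM]. Deng, Jiang and Yang [DJY] restricted the location of interior critical points on convex domains in two-dimensional space forms, and bounded the ratio $\|u\|_{L^\infty(\Omega)}/\|u\|_{L^\infty(\partial\Omega)}$. OpenAI [O] then proved that $u$ has no interior critical point on any smooth simply connected planar domain. This has been extended to Hölder domains [Li], and to Lipschitz domains in $\mathbb H^2$ and, under additional hypotheses, in $\mathbb S^2$ [DJYZ].

**Known results in higher dimensions.** Atar and Burdzy [AB] found a starlike, nonconvex counterexample in $\mathbb R^3$. De Dios Pont [dD] found convex counterexamples in all sufficiently large dimensions. His proof passes to the limit $n\to\infty$ and gives no value of $n$. He remarks that tracking the constants "would likely yield a dimension that is too large to be of any practical interest". To my knowledge, no convex counterexample was known in any specified dimension, even to the stronger assertion that $u$ has no interior critical point.

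**Theorem A.** *For every $n\ge13$ there is a simple, centrally symmetric body $\Omega\subset\mathbb R^n$ such that*
$$\max_{\overline\Omega}u>\max_{\partial\Omega}u,\qquad \min_{\overline\Omega}u<\min_{\partial\Omega}u .$$
*It can be taken to be a polytope, or smooth with positive curvature. The same inequalities hold for some smooth geodesically convex domains in $\mathbb S^n$ and in $\mathbb H^n$.*

**Theorem B.** *For every $n\ge3$ there is a smooth simple body in $\mathbb R^n$ for which $u$ has an interior critical point. The same holds for geodesically convex domains in $\mathbb S^n$ and $\mathbb H^n$.*

By [O], the range $n\ge3$ in Theorem B is sharp. I do not claim that 13 is optimal. Whether the global maximum can be interior for $3\le n\le12$ remains open.

**Outline.** Near a conical boundary point $0$, the function $w=(u(0)-u)/(\mu u(0))$ is close to a quadratic form $\frac12X\cdot HX$ with $\operatorname{tr}H=1$. We shave a layer of slope $\varepsilon$ off the cone, keeping it convex. The matrix $H$ seen at distance $e^{-t/\varepsilon}$ from $0$ then follows an explicit linear ODE in $t$ (Section 3). Three such cuts prove Theorem B (Section 4).

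For Theorem A the cone is $\mathbb R^k\times C$, where $k\ge10$ and $C\subset\mathbb R^3$ is a narrow triangular cone. There are three stages.

1. Ten cuts make the eigenvalue of $H$ along $C$ small, while the maximum of $u$ stays at $0$ (Section 5).
2. One more cut drives this eigenvalue through zero. The maximum leaves the vertex and moves into $\{0\}\times\overline C$ (Section 6).
3. Its direction is selected by an eigenfunction of the equilateral triangle that has an extremum at the centre (Section 7).

The construction starts from a perturbed box, as does [dD]. The iteration in Section 3 uses the compactness method of [Ca]. Reduction to an ODE in $\log r$ is in the spirit of [KM], and quadratic projections are followed across scales in [ASW].

## 2. Standard facts

Boundary conditions are understood weakly, and $B_r$ is the ball of radius $r$ about $0$.

**(R) Regularity.** Let $K$ be open and convex with $0\in\overline K$. Suppose $\Delta v+cv=h$ in $K\cap B_1$ and $\partial_\nu v=g$ on $\partial K\cap B_1$. Then a Hölder norm of $v$ and the mean square of $\nabla v$ on $K\cap B_{1/2}$ are bounded in terms of $\|h\|_\infty$, $\|g\|_\infty$ and the mean square of $v$ on $K\cap B_1$. If $g=0$, the constants depend only on the dimension and a bound for $|c|$. In general they also depend on a lower bound for the inradius of $K\cap B_1$.

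This is De Giorgi–Nash–Moser theory [Ni, St]. The uniformity holds because convex sets satisfy volume doubling and the Poincaré inequality with dimensional constants. In particular, bounded solutions with bounded data on converging convex sets subconverge locally uniformly to a solution of the limit problem.

**(S) Stability.** If bodies $\Omega_j$ converge in the Hausdorff metric to a simple body, then they are eventually simple and their eigenvalues converge. Suitably normalized eigenfunctions converge uniformly. This follows from min–max and (R).

The same holds for thin bodies $\Omega^\delta\subset\Omega\times\{|y'|<\delta\}$ that converge to $\Omega\times\{|y'|<1\}$ after $y'$ is stretched by $1/\delta$, the limit problem being the one on $\Omega$. Indeed, test functions independent of $y'$ give the upper bounds in min–max. For the lower bounds, normalized functions of bounded energy have stretched $y'$-gradient $O(\delta)$. Uniform convergence again follows from (R), with $g=0$.

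**(G) Gradient bound.** If $\Omega$ is simple and $u(p)=\|u\|_\infty=1$, then $|\nabla u|^2\le\mu(1-u^2)$. This is the classical gradient estimate for smooth convex domains [LY], and it passes to all simple bodies by (S). Thus $\arccos u$ is $\sqrt\mu$-Lipschitz, and
$$|\nabla u(X)|\le\mu\,|X-p|. \tag{2.1}$$

## 3. An evolution equation for the Hessian

### 3.1. Model cones

Write $X=(x,y)\in\mathbb R^k\times\mathbb R^m=\mathbb R^n$. We use cones $\Gamma=\mathbb R^k\times C$ of two types. Each comes with a symmetry group $G$ and a space of matrices $\mathcal H$.

* **Type I.** Here $C=(0,\infty)^m$ with $m\in\{1,2\}$. The group $G$ consists of the sign changes of the $x_j$, and $\mathcal H$ consists of all diagonal matrices.
* **Type II.** Here $m=3$ and $C=C_\eta=\{(y',z):z>0,\ y'\in\eta z\triangle\}$, where $\triangle$ is the open equilateral triangle of side 1 centred at $0$. The group $G$ also contains the symmetries of $\triangle$, and $\mathcal H=\{\operatorname{diag}(a_1,\dots,a_k,b,b,b)\}$. We take $\eta$ so small that the first positive Neumann eigenvalue of $\omega=C_\eta\cap\mathbb S^2$ exceeds $2n$.

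Let $\mathcal H_0$ and $\mathcal H_1$ consist of the matrices in $\mathcal H$ of trace 0 and trace 1. Put $q_H(X)=\frac12X\cdot HX$. The faces $F_i$ of $\Gamma$ have outer unit normals $\nu_i$ with $H\nu_i=b_i(H)\nu_i$. Hence every $q_H$ satisfies the Neumann condition on $\partial\Gamma$.

**Lemma 3.1.** *Every $G$-invariant Neumann harmonic function on $\Gamma$ that is homogeneous of degree $\alpha\in(0,2]$ equals $q_P$ for some $P\in\mathcal H_0$.*

*Proof.* In type I, reflection produces a harmonic polynomial that is even in each variable.

In type II, difference quotients and (R) show that all $x$-derivatives are Neumann harmonic and continuous at $0$. By homogeneity and evenness, the function is $\frac12\sum c_jx_j^2+h(y)$, with all $c_j=0$ if $\alpha<2$. Then $h+\frac16(\sum c_j)|y|^2$ is Neumann harmonic on $C$ and has degree $\alpha$. It vanishes, because $\alpha(\alpha+1)\in(0,6]$ is not an eigenvalue of $\omega$. ∎

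**Lemma 3.2.** *Let $g$ be a locally bounded, $G$-invariant, 1-homogeneous function on $\partial\Gamma$. The problem $\Delta Z=0$, $\partial_\nu Z=g$ has a $G$-invariant solution*
$$Z=-q_Q\log|X|+Z_0,\qquad Q\in\mathcal H_0,\quad Z_0\text{ 2-homogeneous}. \tag{3.1}$$
*Every invariant solution with $Z(0)=0$ and growth $O(|X|^2\log|X|)$ at infinity differs from it by some $q_P$, $P\in\mathcal H_0$. The matrix $Q$ is determined by*
$$\operatorname{tr}(PQ)=c\sum_i\int_{F_i}g\,\big(X\cdot P_iX-\operatorname{tr}P_i\big)\,e^{-|X|^2/2}\qquad(P\in\mathcal H_0), \tag{3.2}$$
*where $P_i=P-b_i(P)I$ and $c=c(\Gamma)>0$.*

*Proof.* We have $\Delta(q_Q\log|X|)=(n+2)q_Q/|X|^2$. So on $\Sigma=\Gamma\cap\mathbb S^{n-1}$ we must solve
$$(\Delta_\Sigma+2n)Z_0=(n+2)q_Q,\qquad \partial_\nu Z_0=g .$$
By Lemma 3.1 and the Fredholm alternative, this is possible exactly when $(n+2)\int_\Sigma q_Pq_Q=\int_{\partial\Sigma}g\,q_P$ for all $P\in\mathcal H_0$. This condition determines $Q$.

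By homogeneity, both integrals are positive multiples of the corresponding Gaussian integrals. The Gaussian mean of $q_Pq_Q$ over $\Gamma$ equals its mean over $\mathbb R^n$, which is $\frac12\operatorname{tr}(PQ)$. On a face,
$$\int_{F_i}g|X|^2e^{-|X|^2/2}=n\int_{F_i}g\,e^{-|X|^2/2},\qquad \operatorname{tr}P_i=-nb_i(P).$$
This gives (3.2). Uniqueness follows from separation of variables and Lemma 3.1. ∎

In type II we call $\zeta(\theta)=Z_0(0,\theta)$, $\theta\in\overline\omega$, the *profile* of $g$. It is continuous and well defined up to an additive constant. Suppose the data $g$ converge boundedly almost everywhere on $\partial\Sigma$. Then $Q$ converges, and by (R) the suitably normalized profiles converge uniformly.

### 3.2. Cuts

A *cut* is a $G$-invariant family of convex, 1-homogeneous functions $f_i:\nu_i^\perp\to[0,\infty)$. We extend $f_i$ to be constant in the direction $\nu_i$. For $H\in\mathcal H$ put
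$$g_H=-(H-b_i(H)I)X\cdot\nabla f_i\quad\text{on }F_i .$$
Let $LH\in\mathcal H_0$ be the matrix $Q$ that Lemma 3.2 assigns to $g_H$. The map $L$ is linear, and $LI=0$.

Formula (3.2) makes the equation $H'=LH$ explicit. Suppose the cone has type II, or has type I with only one face cut. Let $b$ be the eigenvalue of $H$ normal to the cut faces. Let $h_i$ be the remaining diagonal entries, which in type II are the $a_i$. Up to a positive constant factor in time, the equation is
$$h_i'=-\sum_jM_{ij}(h_j-b),\qquad(\operatorname{tr}H)'=0,\qquad M_{ij}=\mathbb E\big[(X_i^2-1)X_j\partial_jf\big]. \tag{3.3}$$
Here $\mathbb E$ is the Gaussian mean over the cut faces. Differentiating the Gaussian density gives
$$M_{ij}=\partial_{t_i}\partial_{t_j}\,\mathbb E f(e^{t_1}X_1,e^{t_2}X_2,\dots)\big|_{t=0}. \tag{3.4}$$
In type I, contributions of different faces add.

For example, in type I the cut $f=|X_j|$ gives $h_j'=-b'=-c(h_j-b)$ with $c>0$, and leaves the other entries fixed. We say that it *averages* $h_j$ and $b$.

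Call a body $\Omega$ *pointed* if it is simple and $G$-invariant, coincides with $\Gamma$ near $0$, and has $u(0)\ne0$. Normalize $u(0)=1$. Then $w=(1-u)/\mu$ is $G$-invariant and satisfies $\Delta w=1-\mu w$. Step 1 below shows that $w=q_{H_0}+o(|X|^2)$ for some $H_0\in\mathcal H_1$. We call $H_0$ the *state* of $\Omega$.

Given a cut and $T>0$, define the convex set
$$\Gamma_\varepsilon=\{X:\nu_i\cdot X+\varepsilon\tilde f_i(X)<0\text{ for all }i\},\qquad\tilde f_i=(f_i-e^{-T/\varepsilon})_+ .$$
It coincides with $\Gamma$ in a ball of radius $ce^{-T/\varepsilon}$.

**Proposition 3.3.** *Let $\Omega$ be pointed with state $H_0$, and put $H(t)=e^{tL}H_0$. Let $\Omega_\varepsilon\to\Omega$ be $G$-invariant bodies that coincide with $\Gamma_\varepsilon$ in a fixed ball about $0$. Then $\Omega_\varepsilon$ is pointed for small $\varepsilon$, and the following hold.*

**(a)** *With $t=\min\{\varepsilon\log(1/|X|),T\}$,*
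$$w_\varepsilon(X)=q_{H(t)}(X)+o(|X|^2)\qquad\text{as }\varepsilon+|X|\to0 .$$
*In particular, the state of $\Omega_\varepsilon$ tends to $H(T)$.*

**(b)** *Suppose that $0$ is the only maximum point of $u$ and that $H(t)$ is positive definite on $[0,T]$. Then $0$ is the only maximum point of $u_\varepsilon$ for small $\varepsilon$.*

**(c)** *Suppose that $\Gamma$ has type II and that $0$ is the only maximum point of $u$. Suppose that for some $t_*\in(0,T)$,*
$$\text{all }a_j>0\text{ on }[0,t_*],\qquad b>0\text{ on }[0,t_*),\qquad b(t_*)=0,\qquad b'(t_*)<0 .$$
*Suppose also that the profile $\zeta$ of $g_{H(t_*)}$ satisfies $\min_{\overline\omega}\zeta<\min_{\partial\omega}\zeta$. Then, for small $\varepsilon$, all maximum points of $u_\varepsilon$ are interior.*

*Proof.* **Step 1: approximation at every scale.** Fix a ball $B^*$ with closure in $\Gamma\cap B_1$. Let $H_r\in\mathcal H_1$ minimize $\|w_\varepsilon-q_H\|_{L^2(rB^*)}$, and put
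$$e(r)=r^{-2}\sup_{\Gamma_\varepsilon\cap B_r}|w_\varepsilon-q_{H_r}| .$$
Then $H_r$ is continuous in $r$. For each $\vartheta\in(0,1)$,
$$|H_{r'}-H_r|+e(r')\le C_\vartheta\,e(r)\qquad(\vartheta r\le r'\le r). \tag{3.5}$$
On the $i$-th face of $\Gamma_\varepsilon$, the vector $\nu_i+\varepsilon\nabla\tilde f_i$ is an outer normal, and
$$(\nu_i+\varepsilon\nabla\tilde f_i)\cdot\nabla q_H=\varepsilon\big(HX\cdot\nabla\tilde f_i-b_i(H)\tilde f_i\big)=O(\varepsilon|H||X|). \tag{3.6}$$

We claim that there are $\vartheta<1/3$ and $C$ such that, for small $\varepsilon$ and $r$,
$$e(\vartheta r)\le\tfrac12e(r)+C(\varepsilon+r^2)|H_r|. \tag{3.7}$$
Suppose that for a given $\vartheta$ this fails along a sequence with $\varepsilon,r\to0$ and $C\to\infty$. Put
$$N=e(r)+2C(\varepsilon+r^2)|H_r|,\qquad v(X)=\frac{(w_\varepsilon-q_{H_r})(rX)}{Nr^2}.$$
Then $|v|\le1$ in $B_1$ and $v(0)=0$. Also $\Delta v=-\mu_\varepsilon w_\varepsilon(rX)/N\to0$ uniformly, and by (3.6) so do the Neumann data of $v$.

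By (R), a subsequence converges to an invariant Neumann harmonic function on $\Gamma\cap B_1$ that is bounded by 1 and vanishes at $0$. By separation of variables and Lemma 3.1, this limit is $q_P+O(|X|^{2+\gamma})$ with $P\in\mathcal H_0$. Here $\gamma>0$ and the implied constant depend only on $\Gamma$. Hence $\limsup e(\vartheta r)/N\le C_0\vartheta^\gamma$, with $C_0$ independent of $\vartheta$. For small $\vartheta$ this contradicts $e(\vartheta r)>N/2$, and (3.7) follows.

Fix a small $r_0$. Put $r_j=\vartheta^jr_0$ and $m_j=\max_{i\le j}|H_{r_i}|$. Since the traces equal 1, the $m_j$ are bounded below. By (3.5) and (3.7),
$$e(r_j)\le C(\varepsilon+2^{-j})m_j,\qquad m_{j+1}\le\big(1+C(\varepsilon+2^{-j})\big)m_j .$$
So $m_j$ stays bounded for $j=O(1/\varepsilon)$. After decreasing $\gamma$ we obtain
$$|H_r|\le C,\qquad e(r)\le C(\varepsilon+r^\gamma)\qquad\text{for }r_{\min}:=ce^{-T/\varepsilon}\le r\le r_0. \tag{3.8}$$
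For $r\le r_{\min}$ the cut is absent, so (3.7) holds without the term $\varepsilon$. Hence $H_r$ converges and $e(r)\to0$ as $r\to0$, and
$$e(r)+|H_r-H_{r_{\min}}|\le C\varepsilon\qquad(r\le r_{\min}). \tag{3.9}$$
The same argument with no cut shows that the state of $\Omega$ exists.

**Step 2: the first-order term.** Write $H^\varepsilon(t)=H_{e^{-t/\varepsilon}}$. Take a sequence $\varepsilon\to0$ with $t_\varepsilon\to t\in(0,T)$ and $H^\varepsilon(t_\varepsilon)\to H$. With $r=e^{-t_\varepsilon/\varepsilon}$, put
$$Z_\varepsilon(X)=\frac{(w_\varepsilon-q_{H_r})(rX)}{\varepsilon r^2}.$$
By (3.5) and (3.8), $|Z_\varepsilon|\le CR^2\log R$ on $B_R$ for $2\le R\le r^{-1/2}$. Moreover, $Z_\varepsilon(0)=0$ and $\Delta Z_\varepsilon=O(r^2/\varepsilon)$ on bounded sets. Since $e^{-T/\varepsilon}/r\to0$, formula (3.6) and Euler's identity show that the Neumann data converge to $g_H$, locally boundedly and almost everywhere.

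By (R) and Lemma 3.2, a subsequence converges uniformly on bounded sets to a function $Z$ of the form (3.1) with $Q=LH$. This function satisfies $s^{-2}Z(sX)-Z(X)=q_{LH}(X)\log(1/s)$. Take $\log(1/s)=1$ and project onto $\{q_P:P\in\mathcal H_0\}$ in $L^2(B^*)$. Since the sequence was arbitrary, we obtain
$$H^\varepsilon(t+\varepsilon)-H^\varepsilon(t)=\varepsilon\big(LH^\varepsilon(t)+o(1)\big), \tag{3.10}$$
uniformly on compact subsets of $(0,T)$.

**Step 3: proof of (a) and (b).** Fix a small $r_1$. By (S), (3.5) and (3.8),
$$|H_r-H_0|\le Cr_1^\gamma+C\varepsilon\log(1/r)+o(1)\qquad(r_{\min}\le r\le r_1).$$
So (3.10) is an Euler scheme for $H'=LH$ with initial value $H_0$. Near $t=T$ we have $|H^\varepsilon(t)-H^\varepsilon(t')|\le C(|t-t'|+\varepsilon)$ by (3.5) and (3.8). Together with (3.8) and (3.9), this proves (a).

Under the hypotheses of (b), part (a) gives $w_\varepsilon>0$ in a fixed punctured neighbourhood of $0$. Outside it, $w_\varepsilon>0$ by (S). This proves (b).

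**Step 4: proof of (c).** Write $a_j^\varepsilon$ and $b^\varepsilon$ for the entries of $H^\varepsilon$. By continuity there are $t_\varepsilon\to t_*$ with $b^\varepsilon(t_\varepsilon)=0$. Put $r=e^{-t_\varepsilon/\varepsilon}$.

By (3.10), there is a fixed $t_1<t_*$ such that
$$b^\varepsilon(t)\ge c(t_\varepsilon-t)-C\varepsilon\qquad(t_1\le t\le t_\varepsilon).$$
On this interval the $a_j^\varepsilon$ are bounded below by a positive constant, and the error in (3.8) is $O(\varepsilon)$. Hence there is a fixed $R$ such that $w_\varepsilon>0$ for $Rr\le|X|\le e^{-t_1/\varepsilon}$. For larger $|X|$ we have $w_\varepsilon>0$ as in (b). Since $w_\varepsilon(0)=0$, all minimum points of $w_\varepsilon$ lie in $B_{Rr}$.

For $|X|\le R$,
$$\frac{w_\varepsilon(rX)}{\varepsilon r^2}=\frac1{2\varepsilon}\sum_ja_j^\varepsilon(t_\varepsilon)x_j^2+Z_\varepsilon(X).$$
By Step 2, every limit of rescaled minimum points therefore has the form $(0,\rho\theta)$, where $(\rho,\theta)$ minimizes
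$$Z(0,\rho\theta)=\rho^2\big(\tfrac12|b'(t_*)|\log\rho+\zeta(\theta)\big)\qquad\text{over }[0,R]\times\overline\omega .$$
This function is negative for small $\rho>0$. So a minimizer has $\rho>0$, and $\theta$ minimizes $\zeta$. By hypothesis, $(0,\rho\theta)$ is then an interior point of $\Gamma$. Since $r^{-1}\Gamma_\varepsilon\to\Gamma$ locally, the minimum points of $w_\varepsilon$ are interior for small $\varepsilon$. ∎

The proof is unchanged if $f_i$ is replaced by $s_i(\varepsilon)f_i$ with convergent $s_i(\varepsilon)\in[0,1]$. Hence (a) holds uniformly over the cuts $(s_if_i)$ with $s_i\in[0,1]$.

## 4. Proof of Theorem B

Take $\Gamma=\mathbb R\times(0,\infty)^2$ and write states as $(a,b_1,b_2)$. The box $(-1,1)\times(0,1)\times(0,\pi)$ is pointed, with $u=\cos y_2$ and state $(0,0,1)$. We apply Proposition 3.3(a) three times, each time with $\Omega_\varepsilon=\Omega\cap\Gamma_\varepsilon$.

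**First cut.** Cut the face $y_2=0$ by $f=(|x|-y_1)_+$. Since
$$\mathbb E f(\sigma_0x,\sigma_1y_1)=\sqrt{2/\pi}\,\Big(\sqrt{\sigma_0^2+\sigma_1^2}-\sigma_1\Big),$$
formula (3.4) gives, up to a positive factor,
$$M=\begin{pmatrix}3&-1\\-1&3-2\sqrt2\end{pmatrix},\qquad\det M=8-6\sqrt2<0 .$$
By (3.3), $L$ is symmetric on $\mathcal H_0$, with quadratic form $-M$ in the coordinates $(a-b_2,b_1-b_2)$. So it has one negative eigenvalue and one positive eigenvalue $\lambda$.

An eigenvector $(v_0,v_1,v_2)$ for $\lambda$ satisfies
$$\lambda v_0=-3v_0+v_1+2v_2=-4v_0+v_2 .$$
We may therefore take $v_0,v_2>0$. The initial state has inner product $v_2>0$ with this vector, so $a(t)\to+\infty$. By stopping at a suitable time we obtain a pointed body with $a>1$ as close to 1 as we wish.

**Second cut.** Cut the face $y_2=0$ by $|y_1|$, with $T$ large. This averages $b_1$ and $b_2$, whose sum is $1-a<0$. We obtain a pointed body with $b_1,b_2<0$ and state as close to $(1,0,0)$ as we wish.

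**Third cut.** For $s\in[0,1]^2$, cut the face $y_i=0$ by $s_i|x|$ for $i=1,2$, with $T=2$. The equations are
$$b_i'=cs_i(a-b_i),\qquad a'=-b_1'-b_2' .$$
They describe a Markov chain on three states. From the initial value $(1,0,0)$ they give $b_i(1)>0$ whenever $s_i=1$. By compactness the same is true from our nearby initial value. If $s_i=0$, then $b_i(1)=b_i(0)<0$.

Consider the interior point $p=e^{-1/\varepsilon}(0,1,1)$. Proposition 3.3(a) and interior estimates give
$$\partial_{y_i}w_{\varepsilon,s}(p)=e^{-1/\varepsilon}\big(b_i(1)+o(1)\big),$$
uniformly in $s$. Fix a small $\varepsilon$. The $i$-th derivative is continuous in $s$ by (S), negative when $s_i=0$, and positive when $s_i=1$. By the Poincaré–Miranda theorem, both derivatives vanish for some $s$. The $x$-derivative vanishes by symmetry, so $p$ is a critical point.

**Smoothness, higher dimensions and curvature.** The last argument needs only a continuous family of simple domains, the reflection symmetry, and the strict sign conditions on $\partial[0,1]^2$. These survive each of the following operations.

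* Take the product with a small centred cube in $\mathbb R^{n-3}$. The new derivatives at $(p,0)$ vanish by the new reflection symmetries.
* Mollify the support functions equivariantly and add a small constant [Sch, §3.4]. The bodies become smooth and positively curved.
* Shrink the bodies and place them in the gnomonic chart of $\mathbb S^n$ or the Klein chart of $\mathbb H^n$. Convex sets are geodesically convex there, coordinate reflections are isometries, and the rescaled metrics converge smoothly to the Euclidean one.

This proves Theorem B. ∎

## 5. Preparing the state

From now on $k\ge10$. Let $z$ be the last coordinate, and let $\iota X=\pi e_z-X$. Call a pointed body *peaked* if

* it is $\iota$-invariant and $u\circ\iota=-u$;
* its state is positive definite;
* $0$ is the only maximum point of $u$.

We cut peaked bodies symmetrically, setting $\Omega_\varepsilon=\Omega\cap\Gamma_\varepsilon\cap\iota\Gamma_\varepsilon$. Proposition 3.3 applies because $0$ is interior to $\iota\Gamma$. By simplicity, the eigenfunction stays odd under small $\iota$-invariant perturbations. Put
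$$a^\circ=(2^{-1},2^{-2},\dots,2^{-10},0,\dots,0)\in\mathbb R^k .$$

**Lemma 5.1.** *For $\Gamma=\mathbb R^k\times(0,\infty)$ there are peaked bodies with state arbitrarily close to $\operatorname{diag}(a^\circ,2^{-10})$.*

*Proof.* We first find peaked bodies with state close to $\operatorname{diag}(0,\dots,0,1)$. Let $\phi$ be a smooth, even, convex function on $[-1,1]$ that vanishes on $[-\frac12,\frac12]$ but not identically. Put $F(x)=\sum\phi(x_j)$ and consider
$$\{x\in(-1,1)^k,\ \ \varepsilon F(x)<z<\pi-\varepsilon F(x)\}.$$
At $\varepsilon=0$ this body is simple, with $u=\cos z$. First-order perturbation theory and (R) give $u_\varepsilon=\cos z+\varepsilon v_\varepsilon$, where $v_\varepsilon(0)=0$ and $v_\varepsilon\to v$ uniformly. Near $0$ the boundary is flat, so the convergence there is in $C^2$.

The limit $v$ is odd about $z=\pi/2$ and satisfies
$$(\Delta+1)v=\text{const}\cdot\cos z,\qquad\partial_zv=F\ \text{ at }z=0,$$
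with Neumann conditions on the sides. Hence $v=\sum_jv_0(x_j,z)$, where $v_0$ is the solution for $k=1$.

On $(0,1)\times(0,\pi/2)$, the function $\xi=\partial_xv_0$ solves $(\Delta+1)\xi=0$. It has outer normal derivative $-\phi'\le0$ on $z=0$ and vanishes on the other three sides. The first eigenvalue of this mixed problem is $\pi^2+1>1$. So the maximum principle and Hopf's lemma give $\xi<0$ for $0<x<1$ and $0\le z<\pi/2$. After reflection in $z=0$ near the origin, Hopf's lemma also gives $\partial_x\xi(0,0)<0$.

Thus $v(\cdot,0)$ has a unique, nondegenerate maximum at $0$. It follows that the maximum points of $u_\varepsilon$ tend to $0$, and that $D^2u_\varepsilon$ is negative definite in a fixed neighbourhood of $0$. Since $\nabla u_\varepsilon(0)=0$, the body is peaked for small $\varepsilon$. Its state tends to $\operatorname{diag}(0,\dots,0,1)$.

Now cut by $|x_1|,|x_2|,\dots,|x_{10}|$ in turn, each time with $T$ large and then $\varepsilon$ small. The $j$-th cut averages $a_j$ and $b$. Averaging preserves positive definiteness, so Proposition 3.3(a) and (b) give the result. ∎

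**Lemma 5.2.** *For every type II cone with $\eta<2^{-14}$ there are peaked bodies in $\mathbb R^{k+3}$ with state arbitrarily close to*
$$H^\circ:\qquad a=a^\circ,\quad b=2^{-10}/3 .$$

*Proof.* Take $\Omega\subset\mathbb R^{k+1}$ from Lemma 5.1, with state $\operatorname{diag}(a,\beta)$ and $\beta>2^{-11}$. Put
$$\Omega^\delta=\{(x,y',z):(x,z)\in\Omega,\ |y'|<\delta\}\cap\Gamma\cap\iota\Gamma .$$
By (S), $\Omega^\delta$ is simple for small $\delta$, and its eigenfunction $u_\delta$ is odd and converges uniformly to $u(x,z)$. We normalize $\max u_\delta=\|u_\delta\|_\infty=1$.

In a fixed ball about $0$ we have $\Omega^\delta=\mathbb R^k\times K_\delta$, where $K_\delta=C_\eta\cap\{|y'|<\delta\}$. There the $x$-derivatives of $u_\delta$ solve the same Neumann equation. By difference quotients and (R), each of them is bounded independently of $\delta$ in a smaller ball. By interpolation, $D_x^2u_\delta\to D_x^2u$ uniformly near $0$.

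Let $p$ be a maximum point of $u_\delta$. Then $p\to0$ as $\delta\to0$. Near $0$ the function $u_\delta$ is even and strictly concave in $x$, so $p=(0,y_p',z_p)$.

Suppose $z_p>0$. The function $U(y)=u_\delta(0,y)$ satisfies the Neumann condition on $\partial K_\delta$ near $0$. For small $\delta$,
$$-\Delta U=\mu_\delta u_\delta+\Delta_xu_\delta\ge\mu_\delta\beta/2\qquad\text{on }K_\delta\cap\{z<z_p\}.$$
Let $S=K_\delta\cap\{z=z_p\}$. Its diameter is at most $\eta z_p$. By convexity, the part of $K_\delta$ below $S$ has volume at least $z_p|S|/3$. The divergence theorem and (2.1) give
$$\frac{\mu_\delta\beta}{6}\,z_p|S|\le\int_S|\partial_zU|\le\mu_\delta\,\eta\,z_p|S| .$$
This contradicts $\eta<\beta/6$. Hence $p=0$.

The $x$-entries of the state of $\Omega^\delta$ tend to $a$, because $D_x^2u_\delta(0)\to D_x^2u(0)$. Since the trace is 1, the remaining entries tend to $\beta/3$. ∎

## 6. A cut that drives $b$ through zero

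Put $\hat x=(x_6,\dots,x_{10})$, $\kappa=5/12$ and $\tau=3/4$. For $\varsigma\ge0$ define
$$f(x,\rho)=\max\{\kappa|x_1|+\tau\rho,\ \ |\hat x|,\ \ (\tau+\varsigma)\rho\}. \tag{6.1}$$
Let $x$ be a standard Gaussian vector in $\mathbb R^k$. Let $\rho$ be the length of an independent standard Gaussian vector in $\mathbb R^2$. Consider the system
$$a_i'=-\sum_jM_{ij}(a_j-b),\qquad3b'=-\sum_ia_i',\qquad M_{ij}=\mathbb E\big[(x_i^2-1)x_j\partial_jf\big]. \tag{6.2}$$

**Lemma 6.1.** *For small $\varsigma\ge0$, the solution of (6.2) starting at $H^\circ$ has a first zero $t_*$ of $b$. Moreover $b'(t_*)<0$, and $a_1,\dots,a_{10}>0$ on $[0,t_*]$. The $a_j$ with $j>10$ are constant.*

*Proof.* We have $M_{ij}=0$ unless $i,j\in\{1,6,\dots,10\}$, so all the other $a_j$ are constant. The remaining assertions are stable under small changes of $M$. We may therefore take $\varsigma=0$, in which case the third entry in (6.1) is redundant.

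**The coefficients.** Let $R_l$ be the length of an independent standard Gaussian vector in $\mathbb R^l$, and put
$$\Phi_l(\kappa,s)=\mathbb E\max\{\kappa|x_1|+\tau\rho,\ \sqrt s\,R_l\},\qquad K=\kappa\partial_\kappa,\qquad D=2s\partial_s .$$
By (3.4), at $s=1$ and with sums over $6,\dots,10$,
$$M_{11}=K^2\Phi_5,\qquad\sum_jM_{1j}=DK\Phi_5,\qquad\sum_{i,j}M_{ij}=D^2\Phi_5 .$$
The density of $R_{l+2}$ is $r^2/l$ times that of $R_l$. Hence $\Phi_{l+2}=(1+D/l)\Phi_l$, and
$$\Phi_5=\mathcal T\Phi_1,\qquad\mathcal T=1+4s\partial_s+\tfrac43s^2\partial_s^2 .$$
The operator $\mathcal T$ commutes with $K$ and $D$.

Put $U=\sqrt{s+\tau^2}$, $V=\sqrt{s+\kappa^2}$ and $N=s+\kappa^2+\tau^2$. We claim that
$$K\Phi_1=\sqrt{\tfrac2\pi}\,\kappa h,\qquad D\Phi_1=\sqrt{\tfrac2\pi}\,\tilde h,\qquad\text{where}\quad h=\frac{\tau U+\kappa V}{N},\quad\tilde h=\frac{s\,(V-\kappa\tau/U)}{N}. \tag{6.3}$$
By homogeneity it suffices to check this for $s=1$ and arbitrary $\kappa,\tau>0$. Let $\Psi=x^2+\rho^2+(\kappa x+\tau\rho)^2$. Since $2N\rho=V^2\partial_\rho\Psi-\kappa\tau\,\partial_x\Psi$,
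$$\mathcal I:=\frac2\pi\int_0^\infty\!\!\int_0^\infty\rho\,e^{-\Psi/2}\,dx\,d\rho=\sqrt{\tfrac2\pi}\;\frac{V-\kappa\tau/U}{N}.$$
Gaussian integration by parts gives
$$D\Phi_1=\mathbb E\big[R_1;\,R_1>\kappa|x_1|+\tau\rho\big]=\mathcal I,$$
$$K\Phi_1=\kappa\,\mathbb E\big[|x_1|;\,R_1<\kappa|x_1|+\tau\rho\big]=\kappa\Big(\sqrt{\tfrac2\pi}\,\frac\tau U+\kappa\,\mathcal I\Big),$$
where we used $\mathbb P(R_1<\tau\rho)=\tau/U$. These formulas simplify to (6.3).

For our parameters and $s=1$ we have $U=5/4$, $V=13/12$ and $N=125/72$. So the Taylor coefficients $c_i$ in powers of $s-1$ are rational. To six decimals they are:

| | $c_0$ | $c_1$ | $c_2$ | $c_3$ |
|---|---|---|---|---|
| $h$ | 0.8 | −0.177231 | 0.050841 | −0.010384 |
| $\partial_\kappa(\kappa h)$ | 0.938462 | −0.127155 | −0.001295 | not needed |
| $\tilde h$ | 0.48 | 0.515446 | −0.063719 | −0.006123 |

At $s=1$, the operator $\mathcal T$ gives $c_0+4c_1+\frac83c_2$, and $D\mathcal T$ gives $10c_1+\frac{80}3c_2+16c_3$. We absorb the factor $\sqrt{2/\pi}$ into time. Then, to the digits shown,
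$$M_{11}=0.17766,\qquad\sum_jM_{1j}=-0.24279,\qquad\sum_{i,j}M_{ij}=3.3573 .$$

**The trajectory.** Let $\bar a$ be the mean of $a_6,\dots,a_{10}$, and put $p_1=a_1-b$ and $p_2=\bar a-b$. By symmetry in $\hat x$, the system (6.2) gives
$$\begin{aligned}3b'&=-0.06513\,p_1+3.1145\,p_2,&\qquad5\bar a'&=0.24279\,p_1-3.3573\,p_2,\\ p_1'&=-0.15595\,p_1-0.7954\,p_2,&p_2'&=0.07027\,p_1-1.7096\,p_2 .\end{aligned}$$
The initial values are $3b=1/1024$, $p_1=1535/3072$ and $p_2=11/1920$. The inequalities below allow for the rounding.

On the rectangle $0.48\le p_1\le0.5$, $0\le p_2\le0.011$ we have
$$-0.087<p_1'<0,\qquad0<p_2'<0.036,\qquad\bar a'>0 .$$
So the solution stays in this rectangle for $0\le t\le1/8$. On this interval $3b''=0.229\,p_1-5.273\,p_2$ is decreasing, and hence less than $0.085$. Also $3b'(0)<-0.0146$. Therefore $b'<0$ on $[0,1/8]$, and
$$3b(1/8)<\frac1{1024}-\frac{0.0146}{8}+\frac{0.085}{128}<-0.00018 .$$
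Thus $b$ has a first zero $t_*<1/8$, and $b'(t_*)<0$.

On $[0,t_*]$ we have $a_1=p_1+b>0$. For $6\le j\le10$,
$$(a_j-\bar a)'=-\lambda(a_j-\bar a),\qquad\lambda=M_{66}-M_{67}=\tfrac12\,\mathbb E\Big[\frac{(x_6^2-x_7^2)^2}{|\hat x|};\ f=|\hat x|\Big]\ge0 .$$
Since $\bar a$ increases, $a_j(t)\ge\min\{a_j(0),\bar a(0)\}>0$. ∎

We now fix $\varsigma>0$ as in Lemma 6.1 and put
$$\mathfrak g(x,\rho)=\sum_ja_j(t_*)\,x_j\partial_jf(x,\rho).$$
This function is 1-homogeneous, nonnegative and not identically zero. Because $\varsigma>0$, it vanishes for $|x|\le c\rho$.

## 7. The profile

Let $J\subset\partial\omega$ be the radial projection of the middle thirds of the three sides of $\eta\triangle\times\{1\}$. On the boundary of the type II cone consider the data
$$g_H^\infty=-\mathbf 1_J(y/|y|)\sum_j(a_j-b)\,x_j\partial_jf(x,|y|).$$
Let $L^\infty H$ be the matrix that Lemma 3.2 assigns to $g_H^\infty$. On a planar sector with Gaussian measure, $|y|$ has the law of $\rho$ in Section 6. So by (3.2), the equation $H'=L^\infty H$ is (6.2) up to a positive factor in time. Whatever the value of $\eta$, the data at the first zero of $b$ are $-\mathfrak g\mathbf 1_J$.

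**Lemma 7.1.** *There are arbitrarily small $\eta$ for which the profile $\zeta$ of $-\mathfrak g\mathbf 1_J$ satisfies $\min_{\overline\omega}\zeta<\min_{\partial\omega}\zeta$.*

*Proof.* **Expansion.** Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the Neumann eigenvalues of $\omega$ on functions invariant under the symmetries of $\triangle$. Let $\varphi_j$ be orthogonal eigenfunctions of mean square 1, and let $\beta_j$ be the mean of $\varphi_j$ over $J$.

For $\lambda>2n$, let $W_\lambda\in H^1(\mathbb S^{n-1})$ solve
$$\Big(-\Delta_{\mathbb S^{n-1}}-2n+\frac\lambda{|y|^2}\Big)W_\lambda=\frac{\mathfrak g(x,|y|)}{|y|}. \tag{7.1}$$
Since $y\in\mathbb R^3$, the right side is in $L^2$, and the quadratic form is bounded by Hardy's inequality. The form is coercive because $|y|\le1$. So the solution exists, is unique, and depends only on $x$ and $|y|$. By the maximum principle it is positive where $y\ne0$. Its value $\sigma(\lambda)$ on $\{x=0\}$ is therefore a positive continuous function of $\lambda$.

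Test the problem for $Z$ in Lemma 3.2 with functions $\psi(x,|y|)\varphi_j(y/|y|)$, $j\ge1$. The logarithmic term drops out, since it does not depend on $y/|y|$. We find that $Z_j(x,\rho)=\int_\omega Z(x,\rho\theta)\varphi_j(\theta)\,d\theta$ is 2-homogeneous and solves
$$\big(-\Delta+\lambda_j|y|^{-2}\big)Z_j=-|J|\,\beta_j\,\mathfrak g/|y|\qquad\text{in }\mathbb R^k\times\mathbb R^3 .$$
Hence $Z_j=-|J|\beta_jW_{\lambda_j}$ on the unit sphere, and
$$\zeta=\text{const}-\frac{|J|}{|\omega|}\sum_{j\ge1}\beta_j\,\sigma(\lambda_j)\,\varphi_j. \tag{7.2}$$

**The first term.** As $\eta\to0$, the metric of $\omega$, rescaled by $1/\eta$ and pulled back to $\triangle$, converges smoothly to the flat metric.

By reflection, an invariant Neumann eigenfunction of $\triangle$ extends to a function that is periodic under the vertex lattice of the triangular tiling. The two smallest nonzero squared lengths in the dual lattice have ratio 3. The shortest vectors give exactly one invariant function up to a factor, namely
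$$\varphi=\cos2\pi s_1+\cos2\pi s_2+\cos2\pi s_3,$$
where $s_1,s_2,s_3$ are barycentric coordinates. So $\lambda_2\ge2\lambda_1$ for small $\eta$. With a suitable sign, $\varphi_1$ converges uniformly to a positive multiple of $\varphi$.

At the centre of $\triangle$ we have $\varphi=-3/2$. On a side, parametrized by $s\in[0,1]$, we have $\varphi=1+2\cos2\pi s\ge-1$, and this is negative on the open middle third. Hence there is $c_0>0$ such that, for all small $\eta$,
$$\beta_1\le-c_0,\qquad\min_{\overline\omega}\varphi_1\le\min_{\partial\omega}\varphi_1-c_0. \tag{7.3}$$

**The other terms.** The constant $C/(\lambda-2n)$ is a supersolution of (7.1), so $W_\lambda$ is bounded as $\lambda\to\infty$. In a fixed neighbourhood of $\{x=0\}$ we have $\mathfrak g=0$, and so $\Delta W_\lambda\ge(\lambda-2n)W_\lambda$ there. Comparison with a radial solution on a fixed geodesic ball gives $\sigma(\lambda)\le Ce^{-c\sqrt\lambda}$.

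Fix an exponent $d$. The function $\lambda^d\sigma(\lambda)$ is positive and tends to zero, so it attains its maximum on every half-line $[\Lambda,\infty)$ with $\Lambda>2n$. Also, $\lambda_1$ is continuous in $\eta$ and tends to infinity as $\eta\to0$. So there are arbitrarily small $\eta$ for which $\lambda_1$ is such a maximum point. For these $\eta$,
$$\sigma(\lambda_j)\le(\lambda_1/\lambda_j)^d\,\sigma(\lambda_1)\qquad(j\ge1).$$
Comparison with the flat triangle gives, uniformly for small $\eta$ and $j\ge2$,
$$\lambda_j/\lambda_1\ge\max(2,cj),\qquad|\beta_j|\le\|\varphi_j\|_\infty\le C\lambda_j/\lambda_1 .$$
Therefore
$$\sum_{j\ge2}|\beta_j|\,\sigma(\lambda_j)\,\|\varphi_j\|_\infty\le C^2\sigma(\lambda_1)\sum_{j\ge2}\max(2,cj)^{2-d}.$$
The constants $c$, $C$ and $c_0$ do not depend on $d$. Choose $d$ so that the right side is less than $\frac12c_0^2\,\sigma(\lambda_1)$. Then (7.2) and (7.3) prove the lemma. ∎

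## 8. Proof of Theorem A

Let $k=n-3\ge10$. Fix $\eta<2^{-14}$ as in Lemma 7.1.

We first approximate $g^\infty_H$ by the data of genuine cuts. On the plane of the $i$-th face of $C_\eta$, let $\ell_i$ be a maximum of two linear functions that is negative exactly on the open sector over $J$. Choose the family $(\ell_i)$ invariant under the symmetries of $\triangle$. For $\Lambda>0$ put
$$f_i^\Lambda(x,y)=\max\{f(x,|y|),\ \Lambda\ell_i(y)\}.$$
These functions are convex, nonnegative and 1-homogeneous, so they form a cut.

On the sector, $f_i^\Lambda=f$. At each point outside its closure, $\nabla_xf_i^\Lambda=0$ for large $\Lambda$. The data $g_H^\Lambda=-\sum_j(a_j-b)x_j\partial_jf_i^\Lambda$ involve only $x$-derivatives, which are bounded independently of $\Lambda$. Hence $g_H^\Lambda\to g_H^\infty$ boundedly almost everywhere on $\partial\Sigma$. By the remark after Lemma 3.2, $L^\Lambda\to L^\infty$ and the profiles converge uniformly.

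The conclusions of Lemmas 6.1 and 7.1 are a transversal zero and strict inequalities. They therefore persist for the cut $(f_i^\Lambda)$ with a fixed large $\Lambda$, and for all initial states in a neighbourhood of $H^\circ$.

By Lemma 5.2 there is a peaked body $\Omega$ whose state lies in this neighbourhood. Its entries $a_j$ with $j>10$ are positive. They are constant along the trajectory, because the cut does not depend on those variables. So all hypotheses of Proposition 3.3(c) hold once $T$ exceeds the first zero of $b$.

It follows that for small $\varepsilon$ the centrally symmetric body
$$\Omega_\varepsilon=\Omega\cap\Gamma_\varepsilon\cap\iota\Gamma_\varepsilon$$
is simple, and that all maximum points of $u_\varepsilon$ are interior. Since $u_\varepsilon$ is odd, all its minimum points are interior too. This gives the two strict inequalities of Theorem A.

By (S), these inequalities hold for every body close enough to $\Omega_\varepsilon$ in the Hausdorff metric. Such bodies include centrally symmetric polytopes and centrally symmetric smooth bodies of positive curvature. Shrinking a smooth example in the gnomonic or Klein chart, as in Section 4, gives the examples in $\mathbb S^n$ and $\mathbb H^n$. ∎
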